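\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{remar}[prop]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\rk}{rk}
\newcommand{\OO}{\mathcal O}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\XX}{\mathbb X}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
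\newcommand{\fl}{\mathfrak l}
\newcommand{\ii}{\mathfrak i}
\newcommand{\mm}{\mathfrak m}
\newcommand{\qq}{\mathfrak q}
\newcommand{\eps}{\varepsilon}
\newcommand{\Kbar}{\overline K}
\newcommand{\Abar}{\overline{\mathcal A}}
\newcommand{\mumax}{\mu_{\max}}
\newcommand{\mumin}{\mu_{\min}}

\title[On families of abelian varieties in characteristic $p$]{On the Kodaira dimension of the base of a family of abelian varieties in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider varieties in characteristic $p$ which carry a family of $g$-dimensional abelian varieties whose isogeny class varies maximally. We prove that they are of log general type when the degeneration is tame, and of general type when the family has a full level $n$ structure with $n\ge c(g)p^g$. In particular, at such levels every subvariety of the Siegel moduli space which meets the ordinary locus is of general type.
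\end{abstract}

\maketitle

\section{Introduction}

This paper is about the birational geometry of varieties which parametrize abelian varieties in characteristic $p$. Over the complex numbers, a variety with a generically finite map to the Siegel moduli space is of log general type, and it is of general type if the level is large in terms of the dimension of the abelian varieties. Both assertions fail in characteristic $p$, where the moduli spaces contain complete rational curves at every level. We prove that both become true once the variation of a family is measured up to isogeny. No condition is imposed on $p$, on the Newton polygon, on the degree of the polarization, or on the dimension and singularities of the base, and the map to the moduli space may be inseparable.

We now fix some notation and state the results. Let $k$ be an algebraically closed field of characteristic $p>0$, and let $X$ be a normal projective variety over $k$ of dimension $d\ge 1$ with function field $K$. A Weil $\QQ$-divisor on $X$ is \emph{big} if it is $\QQ$-linearly equivalent to the sum of an ample and an effective $\QQ$-divisor. A variety is \emph{of general type} if every normal projective model of its function field has big canonical divisor. This is the usual notion whenever a smooth projective model exists.

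Let $A$ be an abelian variety of dimension $g$ over $K$, and let $D$ be the sum of the prime divisors of $X$ at which $A$ has bad reduction. We write $\Var(A)$ for the least transcendence degree over $k$ of an algebraically closed field $\Phi$, with $k\subset\Phi\subset\Kbar$, such that $A_{\Kbar}$ is \emph{isogenous} to an abelian variety defined over $\Phi$. We say that $A$ has \emph{level $n$} if $n$ is prime to $p$ and all the $n$-torsion points of $A$ are $K$-rational. Our main result is as follows.

\begin{thm}\label{A}
For each $g\ge1$ there is an integer $c(g)\ge 2$, independent of $p$, with the following property. If $\Var(A)=d$ and $A$ has level $n\ge3$, then
\[K_X+\Bigl(1-\frac{n}{c(g)p^g}\Bigr)D\]
is big. In particular $K_X+D$ is big, and if $n\ge c(g)p^g$ then $X$ is of general type.
\end{thm}

Let $\cA_{g,\delta,n}$ be the moduli scheme over $k$ of $g$-dimensional abelian varieties with a polarization of degree $\delta^2$ and a full level $n$ structure. We allow $p$ to divide $\delta$.

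\begin{thm}\label{B}
Let $n\ge c(g)p^g$ be prime to $p$. Then every subvariety of $\cA_{g,\delta,n}$ of positive dimension which meets the ordinary locus is of general type, and so is every generically finite cover of such a subvariety.
\end{thm}

\begin{remar}
One cannot replace ``isogenous'' by ``isomorphic'' in the definition of $\Var(A)$, nor omit the hypothesis on the subvariety in Theorem \ref{B}. Indeed, Moret-Bailly \cite{MB81} constructed a non-isotrivial family of supersingular abelian surfaces over $\mathbb P^1$, and it has every level prime to $p$.
\end{remar}

\begin{remar}
For the bigness of $K_X+D$ it suffices that $A$ is semistable, or that $p>2g+1$; see Corollary \ref{tame}. Some such condition is needed: for $p=2$ the non-isotrivial elliptic curve $y^2+xy=x^3+t$ has good reduction over $\mathbb G_m$.
\end{remar}

\begin{remar}
A variety of general type in characteristic $p$ may be uniruled. The varieties in Theorem \ref{A} with $n\ge c(g)p^g$ are not, because the hypotheses of the theorem pass to all finite extensions of $K$, inseparable ones included.
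\end{remar}

\begin{remar}
We have not tried to make $c(g)$ explicit. We do not know whether the factor $p^g$ can be removed.
\end{remar}

\subsection{The idea of the proof}
Bigness can be tested against \emph{degree functions}, which are linear forms on the class group of $X$ that are non-negative on effective divisors. Each of them gives a theory of slopes for sheaves on $X$. Only the points of codimension one play a role, which is why we need no resolution of singularities. Fix a degree function $\deg$, and put $\Omega=\Omega^1_X(\log D)$.

The argument has two halves. The first bounds the slopes of $\Omega$ by its degree.

\begin{prop}\label{C}
Suppose that $\Var(A)=d$ and that $A$ has level $n\ge3$. Then $\deg\Omega\ge0$, and every sheaf $Q$ of rank $r$ satisfies
\[\mumax(Q\otimes\Omega)\le\mumax(Q)+b_r\deg\Omega,\]
where $b_r$ depends only on $r$ and $d$.
\end{prop}

In characteristic zero one would get this from the generic semipositivity of $\Omega$. We use instead a positivity property of the jets of high order. On the formal neighbourhood of the diagonal in $X\times X$ there are two pullbacks of $A$. Consider the locus over which multiplication by $p^j$ extends to a homomorphism between them. Since $\Var(A)=d$, this locus is generically a finite thickening of the diagonal. Its equations vanish to order greater than $j$, but by deformation theory they are sections of a sheaf which does not depend on $j$. Products of these equations therefore generate the jets of order $N$ using poles of order $o(N)$ only. A count of degrees in the quotients by Frobenius powers of the ideal of the diagonal then yields Proposition \ref{C}.

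The second half is an inequality of Arakelov type. Let $h_0$ be the infimum of the degrees of the Hodge bundles of the abelian varieties of level $n$ over $K$ that are isogenous to $A$.

\begin{thm}\label{D}
Under the same hypotheses, $h_0\le b(g)p^g\deg\Omega$, where $b(g)$ depends only on $g$.
\end{thm}

If the Hodge bundle had a very large slope, then by Proposition \ref{C} some step of its Harder--Narasimhan filtration would be horizontal and stable under Verschiebung. Such a step produces an isogeny which lowers the degree. To conclude, we bound $h_0$ from below in terms of two divisors which depend only on the isogeny class: the divisor $D$, and the divisor along which the Newton polygon jumps.

\subsection{Historical remarks}
Over $\mathbb C$, the bigness of $K_X+D$ is a theorem of Zuo \cite{Zuo}. Nadel \cite{Nad} showed that at large level the moduli space contains no curves of genus at most one. Abramovich and V\'arilly-Alvarado \cite{AVA} showed that the level covers of a fixed subvariety are eventually of general type, and Brunebarbe \cite{Bru} proved that a single level, linear in $g$, works for all subvarieties. These proofs rest on curvature.

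In characteristic $p$ most of the earlier results that we know concern curves. The use of Frobenius descent to bound heights goes back to Szpiro \cite{Szp}. Cadoret and Tamagawa \cite{CT} proved that the genus tends to infinity in $\ell$-adic towers over a fixed curve when the monodromy has perfect Lie algebra. R\"ossler \cite{Ros} and Yuan \cite{Yua} studied Hodge bundles over a curve by dividing by subgroups of height one taken from the Harder--Narasimhan filtration, and we borrow this device in section \ref{sec_heights}. Bakker, Shankar and Tsimerman \cite{BST} proved that abelian schemes over a fixed curve are bounded up to $p$-power isogeny, which is close to the case $d=1$ of Theorem \ref{D}. In higher dimension the closest work is that of Alexandre \cite{Ale}, who showed, under smoothness assumptions and for $p\ge g^2+3g+1$, that subvarieties of codimension at most $g-1$ in the Siegel variety are of log general type.

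The division of the proof into two halves follows the treatment of Viehweg's hyperbolicity conjecture by Viehweg--Zuo \cite{VZ} and Campana--P\u aun \cite{CP}. Proposition \ref{C} stands in for the semipositivity theorem of \cite{CP}. Filtering formal functions by order of vanishing in order to compare slopes is familiar from the work of Bost \cite{Bos}. Our treatment of Frobenius pullbacks follows Shepherd-Barron \cite{SB} and Langer \cite{Lan04}.

\subsection{The plan of the paper}
Section \ref{sec_gen} does not involve abelian varieties. There we introduce the positivity condition on jets, Definition \ref{defi_pos}, and derive its numerical consequences, Proposition \ref{slopes}. Section \ref{sec_ab} collects what we need about Hodge bundles in an isogeny class.

In section \ref{sec_jets} we verify the condition on jets, which proves Proposition \ref{C}. Theorems \ref{D} and \ref{A} are proved in section \ref{sec_heights}. Theorem \ref{B} and some further consequences are deduced in section \ref{sec_appl}.

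\section{Generalities}\label{sec_gen}

In this section $X$ is as above, $H$ is a fixed ample divisor, and $D$ is any reduced divisor on $X$. The letter $v$ always denotes a prime divisor of $X$, with local ring $\OO_v\subset K$ and uniformizer $t_v$.

\subsection{Slopes}
By a \emph{sheaf} we mean a reflexive coherent sheaf on $X$. We regard it as a finite dimensional $K$-vector space $Q$ with an $\OO_v$-lattice $Q_v$ for each $v$, such that any basis of $Q$ spans $Q_v$ for almost all $v$. A \emph{morphism} is a $K$-linear map which carries lattices into lattices; the words injective and surjective refer to this linear map. A \emph{global section} is a vector lying in every $Q_v$. If $W'\subset W\subset Q$ are subspaces, then we give $W/W'$ the images of the lattices $W\cap Q_v$. Duals, tensor products and the pullback $F^*$ by the absolute Frobenius are formed lattice by lattice. The class $c_1(Q)\in\Cl(X)$ is additive in filtrations, and $c_1(F^*Q)=p\,c_1(Q)$.

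We call an element of $\Cl(X)_\QQ$ \emph{effective} if it is the class of an effective $\QQ$-divisor.

\begin{defi}
A \emph{degree function} is a $\QQ$-linear map $\deg:\Cl(X)_\QQ\to\mathbb R$ which is non-negative on effective classes and satisfies $\deg H=1$.
\end{defi}

\begin{lem}\label{big}
A class $M\in\Cl(X)_\QQ$ is big if and only if $\deg M>0$ for every degree function.
\end{lem}
\begin{proof}
If $M$ is big then $M-tH$ is effective for some $t>0$, so $\deg M>0$. For the converse let
\[\rho(M')=\inf\{t\in\QQ: tH-M'\text{ is effective}\}.\]
Every prime divisor is a component of a member of some $|mH|$, so this set is non-empty. Intersecting with $H^{d-1}$ shows that it is bounded below and that $\rho(\pm H)=\pm1$. The function $\rho$ is sublinear, so the Hahn--Banach theorem gives a linear map $\deg\le\rho$ with $\deg(-M)=\rho(-M)$. The inequality $\deg\le\rho$ makes $\deg$ a degree function. Hence $\rho(-M)<0$, which says that $M$ is big.
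\end{proof}

Fix a degree function. Put $\deg Q=\deg c_1(Q)$ and $\mu(Q)=\deg Q/\rk Q$. Let $\mumax(Q)$ be the supremum of the slopes of the non-zero subspaces of $Q$, and $\mumin(Q)$ the infimum of the slopes of its non-zero quotients. The next lemma is well known in similar settings, see \cite{GKP}.

\begin{lem}
Every sheaf has a Harder--Narasimhan filtration.
\end{lem}
\begin{proof}
A bijective morphism does not decrease the degree. Hence
\[\deg(W+W')+\deg(W\cap W')\ge\deg W+\deg W'\]
for subspaces $W,W'$ of $Q$. Given this, the usual construction applies once we know that $\mumax(Q)$ is attained for $Q\neq 0$. It is finite, as $Q$ admits an injective morphism to a sum of copies of some $\OO_X(mH)$. Suppose that it is not attained. Let $r$ be the largest rank of a sequence of distinct subspaces $W_i$ with $\mu(W_i)\to\mumax(Q)$. The inequality above gives $\mu(W_i+W_{i+1})\to\mumax(Q)$, contradicting the choice of $r$.
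\end{proof}

We will use the following standard facts without comment. If there is a non-zero morphism $Q\to Q'$ then $\mumin(Q)\le\mumax(Q')$. If it is injective then $\mumax(Q)\le\mumax(Q')$, and if it is surjective then $\mumin(Q)\le\mumin(Q')$. A lower bound for $\mumin$, or an upper bound for $\mumax$, passes from the graded pieces of a filtration to the whole sheaf.

\subsection{Jets}\label{sub_jets}
Let $R$ be the completion of $K\otimes_kK$ along the kernel of the multiplication map, and let $\mm$ be its maximal ideal. We write $x,y:K\to R$ for the two embeddings, and we regard $R$ as a $K$-algebra via $x$.

For each $v$ choose $t_1=t_v,t_2,\dots,t_d\in\OO_v$ whose differentials form a basis of $\Omega^1_{\OO_v/k}$. Put $\eps_i=y(t_i)-t_i$, except that for $v\subset D$ we put $\eps_1=y(t_1)/t_1-1$. Then $R=K[[\eps_1,\dots,\eps_d]]$, and we let
\[R_v=\OO_v[[\eps_1,\dots,\eps_d]].\]
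This is the closed $\OO_v$-subalgebra generated by $y(\OO_v)$ and, if $v\subset D$, by $y(t_v)/t_v$. It is therefore independent of the choices. The images of the $R_v$ turn $P_N=R/\mm^N$ into a sheaf, the sheaf of logarithmic jets. Its subquotient $\mm/\mm^2$ is $\Omega=\Omega^1_X(\log D)$, and $c_1(\Omega)=K_X+D$.

\begin{defi}\label{defi_pos}
The pair $(X,D)$ has \emph{almost positive jets} if there are an effective divisor $\Delta$ and integers $e_N\ge0$ with $e_N/N\to0$ such that, for all large $N$, the sheaf $P_N$ has a filtration each of whose graded pieces $G$ has the property that $G(e_N\Delta)$ is spanned over $K$ by global sections.
\end{defi}

In this situation, for any sheaf $Q$, each $Q\otimes G$ receives a surjective morphism from a sum of copies of $Q(-e_N\Delta)$. Therefore
\begin{equation}\label{jet_bound}
\mumin(Q\otimes P_N)\ge\mumin(Q)-e_N\deg\Delta .
\end{equation}

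\subsection{Numerical consequences}
Assume in this subsection that $(X,D)$ has almost positive jets, and put $\kappa=\deg\Omega$. For a non-zero sheaf $Q$ the sequence $p^{-m}\mumin(F^{m*}Q)$ is non-increasing. It is bounded below, since some twist of $Q$ is spanned by global sections. We denote its limit by $\nu(Q)$. A lower bound for $\nu$ again passes from graded pieces to the whole sheaf.

\begin{lem}\label{count}
We have $\kappa\ge0$. If $Q$ has rank $r\ge1$, then
\[\mumax(Q\otimes\Omega)\le\mu(Q)+r(d+1)\bigl(\mu(Q)-\nu(Q)+\kappa\bigr).\]
\end{lem}
\begin{proof}
Let $q=p^m$, and let $\mm^{[q]}$ be the ideal generated by the $q$-th powers of the elements of $\mm$. The sheaves
\[T=R/\mm^{[q]},\qquad T'=R/(\mm^{[q]})^2\]
are quotients of $P_{(d+1)q}$, and their lattices have bases of monomials in the $\eps_i$.

The graded sheaf of $T$ for the $\mm$-adic filtration is the quotient of the symmetric algebra of $\Omega$ by the $q$-th powers. It arises from $\Omega$ through a representation of $\GL_d$ of dimension $q^d$ with determinant $\det^{q^d(q-1)/2}$. Hence
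\[\mu(T)=(q-1)\kappa/2.\]
By \eqref{jet_bound} we have $\mu(T)\ge-o(q)$ as $m\to\infty$, so $\kappa\ge0$.

The map $f\otimes u\mapsto f^qu$, for $f\in\mm$ and $u\in R$, gives a sequence
\[0\to F^{m*}\Omega\otimes T\to T'\to T\to0,\]
and the monomial bases show that it is exact on lattices. Let $S\subset Q\otimes\Omega$ be a subspace of rank $s\ge1$, and let $M$ be the quotient of $F^{m*}Q\otimes T'$ by $F^{m*}S\otimes T$. Then $M$ is an extension of $F^{m*}Q\otimes T$ by $F^{m*}((Q\otimes\Omega)/S)\otimes T$. Writing $s'=r(d+1)-s$, we obtain
\[\mu(M)=\frac{q-1}{2}\kappa+\frac q{s'}\bigl(r(d+1)\mu(Q)+r\kappa-\deg S\bigr).\]
On the other hand $\mu(M)\ge q\nu(Q)-o(q)$, by \eqref{jet_bound}. We divide by $q$ and let $m\to\infty$ to get
\[\deg S\le s\mu(Q)+s'\bigl(\mu(Q)-\nu(Q)\bigr)+(r+s'/2)\kappa.\]
The lemma follows, because $\mu(Q)\ge\nu(Q)$ and both $s'$ and $r+s'/2$ are at most $r(d+1)$.
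\end{proof}

Define integers $a_r,b_r$, depending only on $r$ and $d$, by
\[a_1=0,\qquad b_r=r(d+1)(a_r+1),\qquad a_{r+1}=a_r+rb_r .\]
They increase with $r$ and with $d$, and $a_r\le b_r$.

\begin{prop}\label{slopes}
Let $Q$ be a non-zero sheaf of rank at most $r$. Then
\begin{itemize}
\item[(i)] $\mumax(Q\otimes\Omega)\le\mumax(Q)+b_r\kappa$;
\item[(ii)] $\mumin(F^*Q)\ge p(\mumin(Q)-b_r\kappa)$;
\item[(iii)] $\mumax(F^*Q)\le p(\mumax(Q)+b_r\kappa)$.
\end{itemize}
\end{prop}
\begin{proof}
We show by induction on $r$ that
\begin{equation}\label{nu}
\nu(Q)\ge\mumin(Q)-a_r\kappa\quad\text{whenever }\rk Q\le r.
\end{equation}
This implies (i), by Lemma \ref{count} applied to the Harder--Narasimhan pieces of $Q$. It implies (ii) directly, and (iii) is the dual of (ii).

The case $r=1$ is clear. Assume \eqref{nu}, and hence (i), for $r$. To prove \eqref{nu} for $r+1$ we may suppose that $Q$ is semistable of rank $r+1$, and that some $F^{m*}Q$ is not. Let $m\ge1$ be the least such integer and put $Q'=F^{m*}Q$. Let $\mu_1>\dots>\mu_l$ be the slopes of its Harder--Narasimhan filtration $W_1\subset\dots\subset W_l=Q'$, and let $i<l$.

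The canonical connection on $Q'=F^*(F^{(m-1)*}Q)$ does not preserve $W_i$. Otherwise, by Cartier descent, $W_i$ would be the pullback of a destabilizing subspace of $F^{(m-1)*}Q$. The connection thus induces a non-zero morphism $W_i\to(Q'/W_i)\otimes\Omega$. Since $Q'/W_i$ has rank at most $r$, part (i) gives $\mu_i\le\mu_{i+1}+b_r\kappa$. Hence $\mu_l\ge\mu(Q')-rb_r\kappa$.

The graded pieces of $Q'$ also have rank at most $r$, so
\[\nu(Q')\ge\mu_l-a_r\kappa\ge\mu(Q')-a_{r+1}\kappa.\]
Dividing by $p^m$ and using $\kappa\ge0$ gives $\nu(Q)\ge\mu(Q)-a_{r+1}\kappa$.
\end{proof}

\section{Isogeny classes}\label{sec_ab}

From now until the end of section \ref{sec_heights}, $A$ is an abelian variety over $K$ of dimension $g$ and level $n\ge3$, and $D$ is its divisor of bad reduction. Let $\cC$ be the class of abelian varieties over $K$ of level $n$ which are $K$-isogenous to $A$. It is stable under duality and under isogenies of $p$-power degree. By Raynaud's criterion \cite[IX, 4.7]{SGA7}, each $B\in\cC$ extends to a semiabelian scheme $\cB_v$ over every $\OO_v$. This extension is unique, homomorphisms extend to it \cite[I.2.7]{FC}, and it is an abelian scheme exactly when $v\not\subset D$. The lattices $\Lie\cB_v$ make $\Lie B$ into a sheaf, and we call its dual $E_B$ the \emph{Hodge bundle}.

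\subsection{Hodge bundles}
Let $\cA_n$ be the moduli space over $k$ of principally polarized abelian varieties of dimension $8g$ with a symplectic level $n$ structure. Let $\Abar_n$ be a smooth projective toroidal compactification of it. It carries a semiabelian scheme, and we write $\omega$ for the determinant of its Hodge bundle. We need the following facts.
\begin{itemize}
\item[(M1)] The first de Rham cohomology of the universal abelian scheme extends to a vector bundle on $\Abar_n$. The Hodge sequence extends to an exact sequence of bundles, and the Gauss--Manin connection has logarithmic poles along the boundary. See \cite[Ch.\,VI]{FC} and \cite[Prop.\,6.9]{Lan12}.
\item[(M2)] There is a proper map $\Abar_n\to\cA_n^*$ to the minimal compactification, which is an isomorphism over $\cA_n$, and $\omega$ is the pullback of an ample bundle \cite[V.2.5]{FC}.
\item[(M3)] There is an integer $w\ge1$, depending only on $g$, such that for every point of $\cA_n$ some section of $\omega^w$ is non-zero at that point and vanishes to order at least $n$ along the boundary.
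\end{itemize}
To obtain (M3), note that at level one the minimal compactification is projective over $\ZZ$, with a power of $\omega$ ample \cite[V.2.3]{FC}. So for some $w$ the cusp forms of weight $w$ over $\ZZ$ have no common zero in the interior. The map from level $n$ to level one is ramified of index $n$ along the toroidal boundary \cite[IV.6.7]{FC}.

For $B\in\cC$ put $B^\sharp=(B\times B^\vee)^4$. By Zarhin's trick $B^\sharp$ has a principal polarization, so it defines a point $z_B\in\cA_n(K)$. For every $v$ this point extends to $\Spec\OO_v\to\Abar_n$. The universal semiabelian scheme pulls back to the model of $B^\sharp$, and the closed point goes to the boundary exactly when $v\subset D$.

\begin{lem}\label{hodge}
Let $B\in\cC$.
\begin{itemize}
\item[(i)] The space $\cH_B=H^1_{\mathrm{dR}}(B/K)$ can be made into a sheaf in such a way that the Gauss--Manin connection maps $\cH_{B,v}$ into $\cH_{B,v}\otimes\Omega_v$, the subspace $E_B$ gets its given lattices, and the bijection $\cH_B/E_B\to\Lie B^\vee$ is a morphism.
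\item[(ii)] $c_1(E_B)=c_1(E_{B^\vee})$ in $\Cl(X)_\QQ$.
\item[(iii)] $8w\,c_1(E_B)-nD$ is effective.
\item[(iv)] If $\Var(A)=d$, then $c_1(E_B)$ is big.
\end{itemize}
\end{lem}
\begin{proof}
For $B^\sharp$ the lattices in (i) are obtained by pulling back (M1). We give the horizontal subspace $\cH_B\subset\cH_{B^\sharp}$ the induced lattices. Part (ii) is the theorem that the Hodge line bundles of a semistable abelian variety and of its dual differ by torsion \cite[IX, Lemme 2.4]{MB85}. It follows that $\omega$ pulls back to $8c_1(E_B)$, and so (iii) follows from (M3).

If $B^\sharp$ is defined over an algebraically closed field $\Phi\subset\Kbar$, then so is each of its abelian subvarieties. Hence, if $\Var(A)=d$, the rational map $X\dashrightarrow\cA_n^*$ given by $z_B$ is generically finite onto its image. Now (iv) follows from (M2).
\end{proof}

\subsection{Isogenies of height one}
The $p$-th power operation on $\Lie B$ is a morphism of sheaves $F^*\Lie B\to\Lie B$. We write $V:E_B\to F^*E_B$ for its dual. Let $\fl\subset\Lie B$ be a subspace with annihilator $W\subset E_B$. Then $\fl$ is stable under the $p$-th power operation if and only if $V(W)\subset F^*W$. In that case $\fl$ is the Lie algebra of a unique subgroup scheme of the Frobenius kernel $B[F]$, and we write $B/\fl$ for the quotient.

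\begin{lem}\label{isog}
Let $B\in\cC$ and suppose that $V(W)\subset F^*W$.
\begin{itemize}
\item[(i)] The quotient $B_1=B/\fl$ lies in $\cC$, and $c_1(E_{B_1})=c_1(E_B)-(p-1)c_1(\fl)$.
\item[(ii)] If $W$ is horizontal in $\cH_B$, then there is $B_2\in\cC$ with
\[c_1(E_{B_2})=c_1(E_B)-\frac{p-1}{p}\,c_1(W)\quad\text{in }\Cl(X)_\QQ.\]
\end{itemize}
\end{lem}
\begin{proof}
(i) The lattice $\fl_v$ is the Lie algebra of a finite flat subgroup $G\subset\cB_v[F]$, and $\cB_v/G$ is the semiabelian model of $B_1$. Its Frobenius kernel is an extension of $G^{(p)}$ by $\cB_v[F]/G$. Taking Lie algebras gives a sequence
\[0\to\fl\to\Lie B\to\Lie B_1\to F^*\fl\to0\]
which is exact on lattices. The formula follows.

(ii) Let $f:B\to B_1$ be the quotient map. Its kernel is killed by $p$ and has order $p^{\dim\fl}$. Over $\Kbar$, de Rham cohomology is the Dieudonn\'e module of the $p$-torsion \cite{Oda}, so the kernel of $f^*:\cH_{B_1}\to\cH_B$ has dimension $\dim\fl$. Since $f^*E_{B_1}=W$, the kernel of $f^*$ on $E_{B_1}$ has the same dimension. Therefore $E_{B_1}=(f^*)^{-1}(W)$. As $f^*$ is horizontal, so is $E_{B_1}$. This means that the Kodaira--Spencer class of $B_1$ vanishes.

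Choose a polarization and a level $n$ structure on $B_1$, and let $K_1\subset K$ be the residue field of the resulting point of the fine moduli scheme \cite[Ch.\,7]{GIT}. Each derivation of $K/k$ defines a trivial first order deformation of $B_1$. By rigidity the polarization and the level structure deform trivially as well. Thus every derivation kills $K_1$, and so $K_1\subset K^p$. It follows that $B_1\cong B_2^{(p)}$ for an abelian variety $B_2$ of level $n$ over $K$. Then $B_2\in\cC$ and $E_{B_1}=F^*E_{B_2}$. The formula follows from (i) and the equality $c_1(\fl)=c_1(W)-c_1(E_B)$.
\end{proof}

\subsection{The Newton divisor}
The formal group of a semiabelian variety over a field of characteristic $p$ is $p$-divisible. We call its height together with its Newton polygon the \emph{type} of the semiabelian variety. Write $\xi\preceq\xi'$ if $\xi$ has smaller height than $\xi'$, or if the heights agree and the polygon of $\xi'$ lies on or above that of $\xi$.

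For a semiabelian scheme over a noetherian $\FF_p$-scheme, the points of type $\preceq\xi$ form an open set. Indeed, the height is upper semicontinuous. Over a reduced subscheme on which it is constant the formal group is a $p$-divisible group, and Grothendieck's specialization theorem \cite[Thm.\,2.3.1]{Kat79} applies.

Let $\xi$ be the type of $A$, and let $Z$ be the sum of the finitely many $v$ at which the special fibre of the semiabelian model has type different from $\xi$. The divisor $Z$ does not change if we replace $A$ by a power or by an isogenous abelian variety.

We call a $p$-divisible group over an extension of $k$ \emph{geometrically constant} if over an algebraic closure it becomes isomorphic to the base change of a $p$-divisible group over $k$.

\begin{lem}\label{newton}
\leavevmode
\begin{itemize}
\item[(i)] There is an integer $w'\ge1$ such that $8w'c_1(E_B)-Z$ is effective for all $B\in\cC$.
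\item[(ii)] There is $B_0\in\cC$ such that $B_0[p^\infty]$ is geometrically constant and $c_1(E_{B_0})$ is the class of a $\QQ$-divisor supported on $Z$.
\item[(iii)] If $\Var(A)=d$, then $Z$ is big.
\end{itemize}
\end{lem}
\begin{proof}
(i) Let $\xi^\sharp$ be the type of $A^8$. Let $Y\subset\cA_n^*$ be the image of the set of points of $\Abar_n$ whose type is not $\preceq\xi^\sharp$. Then $Y$ is closed, and by (M2) it contains none of the points $z_B$. Choose $w'$ so that the ideal sheaf of $Y$, twisted by $\omega^{w'}$, is globally generated. For each $B$ there is then a section of $\omega^{w'}$ which vanishes on $Y$ but not at $z_B$. If $v\subset Z$ then the type of the special fibre of $B^\sharp$ at $v$ is strictly greater than $\xi^\sharp$, so the pullback of this section vanishes at $v$.

(ii) There is a smooth open $U\subset X$, whose complement agrees with $Z$ in codimension one, over which $A$ extends to a semiabelian scheme $\cA$ of constant type. Its formal group $\widehat\cA$ is a $p$-divisible group with constant Newton polygon. By the theorem of Zink and Oort--Zink \cite[Thm.\,2.1]{OZ}, there is an isogeny $\widehat\cA\to\cY$ over $U$ with $\cY$ completely slope divisible.

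We use two properties of such groups \cite[\S1]{OZ}. First, $\cY$ has a filtration by $p$-divisible subgroups whose graded pieces $\cY_i$ satisfy $\cY_i\cong\cY_i^{(p^s)}$ for some $s\ge1$. Second, every geometric fibre of $\cY$ is a direct sum of groups defined over finite fields.

Let $\cB$ be the quotient of $\cA$ by the kernel of the isogeny, and let $B_0$ be its generic fibre. The formal group of $\cB$ is $\cY$. By the first property each $\det\Lie\cY_i$ is killed by $p^s-1$ in the Picard group of $U$, so $c_1(E_{B_0})$ is torsion on $U$. By the second, $B_0[p^\infty]$ is geometrically constant.

(iii) By (ii) the class $mZ-c_1(E_{B_0})$ is effective for large $m$. Now apply Lemma \ref{hodge}(iv).
\end{proof}

Part (iii) is a form of the argument by which Raynaud, in the ordinary case, and Oort \cite{Oor} proved that central leaves are quasi-affine.

\subsection{Fields of definition}

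\begin{lem}\label{fields}
Let $k\subset\Phi_0\subset\Phi$ be algebraically closed fields, and let $B$ be an abelian variety over $\Phi$ with $B[p^\infty]$ geometrically constant. If $B$ is isogenous to an abelian variety defined over $\Phi_0$, then $B$ is itself defined over $\Phi_0$, together with all its polarizations and level structures.
\end{lem}
\begin{proof}
Write $B[p^\infty]\cong\XX_\Phi$ with $\XX$ over $k$, and let $f:C_\Phi\to B$ be an isogeny with $C$ over $\Phi_0$. By the Dieudonn\'e--Manin classification we may replace $C$ by an isogenous variety so that $C[p^\infty]\cong\XX_{\Phi_0}$. The $p$-primary part of $\ker f$ is then the kernel of an endomorphism of $\XX_\Phi$, and all such endomorphisms are defined over $k$. The rest of $\ker f$ is \'etale of order prime to $p$. So $\ker f$, and hence $B$, is defined over $\Phi_0$. The last assertion is the rigidity of homomorphisms and of torsion points.
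\end{proof}

\begin{cor}\label{moduli}
Let $B$ be a polarized abelian variety over $K$ with a level $n$ structure, and let $K_B\subset K$ be the residue field of its moduli point. If $B[p^\infty]$ is geometrically constant, then $K_B$ has transcendence degree $\Var(B)$ over $k$.
\end{cor}
\begin{proof}
One inequality holds because $B$ is defined over $K_B$, and the other is Lemma \ref{fields}.
\end{proof}

\section{Positivity of jets}\label{sec_jets}

The aim of this section is the following result. Together with Lemma \ref{count} and Proposition \ref{slopes} it gives Proposition \ref{C}.

\begin{thm}\label{positive}
If $\Var(A)=d$, then $(X,D)$ has almost positive jets.
\end{thm}

\subsection{Lifting multiplication by $p^j$}
Let $\OO$ be a field or a valuation ring of characteristic $p$. Put $S_N(\OO)=\OO[\eps_1,\dots,\eps_d]/\ii^N$, where $\ii=(\eps_1,\dots,\eps_d)$. Let $\cG$ be a $p$-divisible group over $S=S_N(\OO)$, with reduction $\cG_0$ over $\OO$. Let $\Lambda(\cG_0)$ be the tensor product of the cotangent spaces of $\cG_0$ and of its Serre dual; it is a finite free $\OO$-module. For an ideal $\fb\subset\ii$ we say that $p^j$ \emph{lifts modulo $\fb$} if the endomorphism $p^j$ of $\cG_0$ extends to a homomorphism $\cG_0\otimes_\OO S/\fb\to\cG\otimes_SS/\fb$. Such an extension is unique.

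\begin{lem}\label{obstruction}
For each $j\ge0$ there are an ideal $\fa_j\subset\ii^{j+1}$ and an $\OO$-linear surjection
\[\delta_j:\Lambda(\cG_0)\twoheadrightarrow\fa_j/\ii\fa_j\]
such that $p^j$ lifts modulo $\fb$ if and only if $\fa_j\subset\fb$. Both are compatible with extending $\OO$ and with decreasing $N$.
\end{lem}
\begin{proof}
By rigidity the identity of $\cG_0$ lifts uniquely to a quasi-isogeny $\varphi:\cG_0\otimes_\OO S\to\cG$. The locus over which the quasi-isogeny $p^j\varphi$ is an isogeny is a closed subscheme \cite[Prop.\,2.9]{RZ}. Let $\fa_j\subset\ii$ be its ideal.

The ideal $J=\fa_j/\ii\fa_j$ of $S/\ii\fa_j$ has square zero, and we give it the trivial divided powers. By Grothendieck--Messing theory \cite[V.1.6]{Mes}, the homomorphism $p^j\varphi$ over $S/\fa_j$ induces a map between the values of the covariant Dieudonn\'e crystals on $S/\ii\fa_j$, and it lifts if and only if this map respects the Hodge filtrations. The failure to do so is a map from the cotangent space of the dual of the source to $J\otimes\Lie\cG$. Since $\ii J=0$, it amounts to an $\OO$-linear map $\delta_j:\Lambda(\cG_0)\to J$. Its formation commutes with base change.

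Modulo the image of $\delta_j$ the obstruction vanishes, so $\delta_j$ is surjective by the definition of $\fa_j$. The obstruction is additive in the homomorphism and $pJ=0$, so $p^{j+1}$ lifts modulo $\ii\fa_j$. Thus $\fa_{j+1}\subset\ii\fa_j$, and hence $\fa_j\subset\ii^{j+1}$.
\end{proof}

We apply this with $\OO=K$, $S=P_N$ and $\cG=y^*A[p^\infty]$, and we pass to the limit over $N$. We obtain ideals $\fa_j\subset\mm^{j+1}$ of $R$.

\begin{lem}\label{primary}
If $\Var(A)=d$, then each $\fa_j$ contains a power $\mm^{s_j}$ of $\mm$.
\end{lem}
\begin{proof}
Let $\qq\supset\fa_j$ be a prime ideal and put $R'=R/\qq$. We must show that $\qq=\mm$. By the Serre--Tate theorem \cite[Thm.\,1.2.1]{Kat81}, multiplication by $p^j$ extends compatibly to homomorphisms $x^*A\to y^*A$ over all the rings $R'/\mm^NR'$. By Grothendieck's existence theorem it extends to a homomorphism over $R'$, which is an isogeny because its special fibre is one.

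Let $\Phi$ be an algebraic closure of the fraction field of $R'$, and let $\Phi_0$ be the algebraic closure of $x(K)$ in $\Phi$. Take $B_0$ as in Lemma \ref{newton}(ii), with any polarization and level structure. Over $\Phi$ the variety $y^*B_0$ is isogenous to $x^*A$. Lemma \ref{fields} therefore gives $y(K_{B_0})\subset\Phi_0$. By Corollary \ref{moduli} the field $K$ is algebraic over $K_{B_0}$, so $y(K)\subset\Phi_0$.

The ring $R'\cap\Phi_0$ is a field containing $x(K)$, and it embeds in the residue field $K$ of $R'$. So it equals $x(K)$. Since $x$ and $y$ agree modulo $\mm$, they agree as maps to $R'$. The elements $y(a)-x(a)$ generate $\mm$, and hence $\qq=\mm$.
\end{proof}

\subsection{Integral models}
For $v\not\subset D$ the group $y^*A[p^\infty]$ visibly extends over the lattice of $P_N$ at $v$. We need a substitute for this along $D$.

\begin{lem}\label{model}
For every $v$ there are a valued field extension $L$ of $(K,v)$ of rank one, with valuation ring $\OO_L$, and $p$-divisible groups over the rings $S_N(\OO_L)$, compatible as $N$ varies, which extend $y^*A[p^\infty]$ over $S_N(L)=L\otimes_KP_N$. If $v\not\subset D$ we may take $L=K$ and the groups coming from the abelian scheme over $\OO_v$.
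\end{lem}
\begin{proof}
The last assertion holds because $y(\OO_v)\subset R_v$. Let $v\subset D$ and put $t=t_v$. Let $\OO'$ be a finite unramified extension of the completion of $\OO_v$ over which the reduction of $A$ has split toric part, and let $K'$ be its fraction field. Since $y(t)=t(1+\eps_1)$, the map $y$ extends, by continuity and \'etaleness, to a homomorphism $y:\OO'\to S_N(\OO')$ which lifts the identity.

We recall Raynaud's uniformization, see \cite[\S4]{Ray} and \cite[Ch.\,III]{FC}. There are an extension $G$ of an abelian scheme by a split torus $T$ over $\OO'$, a lattice $Y$, and a homomorphism $u:Y\to G(K')$, such that $A_{K'}[p^\infty]$ is the $p$-divisible group of the $1$-motive $[u]$. Its $p^m$-torsion is the fppf sheaf
\[[u][p^m]=\{(a,z)\in Y\times G: u(a)=z^{p^m}\}\big/\{(p^ma,u(a)):a\in Y\}.\]
Since $G(K')=G(\OO')T(K')$, we can write $u(a)=u_1(a)\,t^{\beta(a)}$, where $u_1:Y\to G(\OO')$ and $\beta$ is a homomorphism from $Y$ to the cocharacters of $T$. Then
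\[(y^*u)(a)=u_2(a)\,t^{\beta(a)},\qquad\text{where }u_2(a)=(y^*u_1)(a)\,(1+\eps_1)^{\beta(a)},\]
and $[u_2]$ is a $1$-motive over $S_N(\OO')$.

Let $L=K'(t^{1/p^\infty})$. Over $S_N(L)$ the maps $(a,z)\mapsto(a,z\,t^{\beta(a)/p^m})$ are isomorphisms $[u_2][p^m]\cong[y^*u][p^m]$, compatible in $m$ and $N$. So the groups $[u_2][p^\infty]$ have the required properties.
\end{proof}

\subsection{Proof of Theorem \ref{positive}}
Fix a $K$-basis $f_1,\dots,f_{g^2}$ of $\Lambda(A[p^\infty])=E_A\otimes E_{A^\vee}$. For each $v$, the reduction modulo $\ii$ of the group in Lemma \ref{model} gives an $\OO_L$-lattice $\Lambda_v$ in $L\otimes_K\Lambda(A[p^\infty])$. For $v\not\subset D$ it is the lattice of the sheaf $E_A\otimes E_{A^\vee}$, and $D$ has finitely many components. So there is an effective divisor $\Delta=\sum\Delta_vv$ such that $t_v^{\Delta_v}f_i\in\Lambda_v$ for all $i$ and $v$. We enlarge $\Delta$ so that $\Omega(\Delta)$ is spanned by global sections. Note that $\Delta$ depends neither on $j$ nor on $N$.

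Fix $j$, write $\fa=\fa_j$, and let $N>s_j$. Then $\fa/\mm\fa$ is a subquotient of $P_N$, and we give it the resulting lattices. It is spanned over $K$ by the elements $\delta_j(f_i)$. We claim that these are global sections of $(\fa/\mm\fa)(\Delta)$.

To see this at $v$, apply Lemma \ref{obstruction} over $\OO_L$ to the group of Lemma \ref{model}. After base change to $L$, the resulting ideal and surjection agree with $\fa$ and $\delta_j$. Hence $\delta_j(t_v^{\Delta_v}f_i)$ is represented by an element of
\[(L\otimes_K\fa P_N)\cap(\OO_L\otimes_{\OO_v}P_{N,v})=\OO_L\otimes_{\OO_v}(\fa P_N\cap P_{N,v}).\]
Since $\OO_L$ is faithfully flat over $\OO_v$, it lies in the lattice of $\fa/\mm\fa$ at $v$. This proves the claim.

Now filter $P_N$ by the images of the ideals $\fa^r\mm^s+\fa^{r+1}$, for $r\ge0$ and $0\le s\le s_j$. As $R_v$ is a ring, multiplication gives surjective morphisms of sheaves from
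\[(\fa/\mm\fa)^{\otimes r}\otimes\Omega^{\otimes s},\qquad s<s_j,\]
onto the graded pieces. So the piece with index $(r,s)$ is spanned by global sections after twisting by $(r+s)\Delta$. Since $\fa\subset\mm^{j+1}$, this piece is zero unless $r\le N/(j+1)$. The least admissible $e_N$ in Definition \ref{defi_pos} therefore satisfies
\[e_N\le\frac N{j+1}+s_j\qquad\text{for all }N>s_j .\]
Since $j$ is arbitrary, $e_N/N\to0$. \qed

\section{Heights}\label{sec_heights}

In this section we assume that $\Var(A)=d$. Then $d\le g(g+1)/2$, because $A_{\Kbar}$ is isogenous to a principally polarized abelian variety. Fix a degree function and put
\[\kappa=\deg(K_X+D),\qquad h(B)=\deg E_B,\qquad h_0=\inf_{B\in\cC}h(B).\]
Lemmas \ref{hodge}(iii) and \ref{newton} give
\begin{equation}\label{lower}
h_0\ge\frac n{8w}\deg D,\qquad h_0\ge\frac1{8w'}\deg Z>0.
\end{equation}
Let $b$ be the value of the constant $b_{2g}$ for $d=g(g+1)/2$, and put $b(g)=2^{g+1}gb$.

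\begin{proof}[Proof of Theorem \ref{D}]
Let $\eta>0$ and choose $B\in\cC$ with $h(B)<h_0+\eta$. By Lemma \ref{hodge}(ii) we also have $h(B^\vee)<h_0+\eta$. Put $\lambda=b\kappa+\eta$. Theorem \ref{positive} shows that $\lambda\ge\eta$, and that Proposition \ref{slopes} holds for sheaves of rank at most $2g$ with $\lambda$ in place of $b_r\kappa$.

We first show that
\begin{equation}\label{lie}
\mumax(\Lie B^\vee)\le2\lambda.
\end{equation}
Suppose not. Let $\fl$ be the first step of the Harder--Narasimhan filtration of $\Lie B^\vee$, and let $\mu>2\lambda$ be its slope. By Proposition \ref{slopes}(ii),
\[\mumin(F^*\fl)\ge p(\mu-\lambda)>\mu=\mumax(\Lie B^\vee).\]
So the $p$-th power operation vanishes on $\fl$. Lemma \ref{isog}(i) now gives $h(B^\vee/\fl)\le h(B^\vee)-\mu<h_0$, which is absurd.

Put $\tau_i=2(2p)^i\lambda$ for $0\le i\le g$. We claim that $\mumax(E_B)\le\tau_g$. Suppose not. The sheaf $E_B$ has at most $g$ slopes, and one of them exceeds $\tau_g$. So one of the $g$ intervals $(\tau_i,\tau_{i+1}]$ contains no slope. Let $W$ be the step of the Harder--Narasimhan filtration formed by the slopes above this interval. Then $W\ne0$ and
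\[\mumin(W)>\tau_{i+1},\qquad\mumax(E_B/W)\le\tau_i.\]
Lemma \ref{hodge}(i) and \eqref{lie} show that $\mumax(\cH_B/W)\le\tau_i$ as well. By Proposition \ref{slopes},
\begin{align*}
\mumax\bigl((\cH_B/W)\otimes\Omega\bigr)&\le\tau_i+\lambda\le\tau_{i+1},\\
\mumax\bigl(F^*(E_B/W)\bigr)&\le p(\tau_i+\lambda)\le\tau_{i+1},
\end{align*}
where the second line is vacuous if $W=E_B$. Therefore the morphisms
\[W\to(\cH_B/W)\otimes\Omega,\qquad W\to F^*(E_B/W),\]
induced by the Gauss--Manin connection and by $V$, both vanish. So $W$ is horizontal and $V(W)\subset F^*W$. Lemma \ref{isog}(ii) gives $B_2\in\cC$ with
\[h(B_2)\le h(B)-\tfrac12\deg W<h(B)-\eta<h_0,\]
which is again absurd.

The claim gives
\[h_0\le h(B)\le g\tau_g=2g(2p)^g(b\kappa+\eta).\]
Letting $\eta\to0$ we obtain $h_0\le b(g)p^g\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Put $c(g)=16w\,b(g)$. For every degree function, Theorem \ref{D} and \eqref{lower} give
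\[\deg(K_X+D)\ge\frac{h_0}{b(g)p^g}>\frac{h_0}{2b(g)p^g}\ge\frac{n}{c(g)p^g}\deg D.\]
The first assertion follows from Lemma \ref{big}. The others follow from it, since adding an effective divisor preserves bigness and $X$ is an arbitrary normal projective model of $K$.
\end{proof}

\section{Applications}\label{sec_appl}

\subsection{Subvarieties of Siegel varieties}
The following statement contains Theorem \ref{B}.

\begin{thm}\label{leaves}
Let $n\ge c(g)p^g$ be prime to $p$. Let $X\dashrightarrow\cA_{g,\delta,n}$ be a rational map which is generically finite onto its image, and let $A$ be the corresponding abelian variety over $K$. If $A[p^\infty]$ is geometrically constant, then $X$ is of general type. This applies if $A$ has $p$-rank at least $g-1$, and also if the image lies in a central leaf.
\end{thm}
\begin{proof}
Corollary \ref{moduli} gives $\Var(A)=d$, so Theorem \ref{A} applies. If the $p$-rank is at least $g-1$, then $A_{\Kbar}[p^\infty]$ is a sum of copies of $\QQ_p/\ZZ_p$ and of $\mu_{p^\infty}$, and of at most one copy of the one-dimensional formal group of height two. On a central leaf the $p$-divisible group is geometrically constant by definition \cite{Oor}.
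\end{proof}

Since the ordinary locus is open, a subvariety which meets it has ordinary generic point. This proves Theorem \ref{B}.

\subsection{Families without level structure}
The next result is a form of Viehweg's hyperbolicity conjecture for abelian varieties in characteristic $p$.

\begin{cor}\label{tame}
Let $A$ be an abelian variety of dimension $g$ over $K$ with $\Var(A)=d$, and let $D$ be its divisor of bad reduction. If $A$ is semistable along $D$, or if $p>2g+1$, then $K_X+D$ is big.
\end{cor}
\begin{proof}
There is an odd prime $\ell\ne p$ such that the inertia groups of $K'=K(A[\ell])$ over $K$ have order prime to $p$. In the semistable case any $\ell$ will do, since inertia acts unipotently. If $p>2g+1$, take $\ell$ to be a primitive root modulo $p$, so that $p$ does not divide the order of $\GL_{2g}(\FF_\ell)$.

Let $\pi:X'\to X$ be the normalization in $K'$. It is unramified in codimension one outside $D$ and tamely ramified along $D$. Hence $\pi^*(K_X+D)=K_{X'}+\pi^{-1}(D)_{\mathrm{red}}$, and this is big by Theorem \ref{A}. So $\pi^*(K_X+D-tH)$ is effective for some $t>0$, and we conclude by pushing forward.
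\end{proof}

\subsection{Arbitrary variation}

\begin{cor}
Let $A$ be an abelian variety of dimension $g$ over $K$ with level $n\ge c(g)p^g$ and $\Var(A)>0$. Then $X$ admits a dominant rational map to a variety of general type of dimension $\Var(A)$.
\end{cor}
\begin{proof}
Take $B_0$ as in Lemma \ref{newton}(ii), with any polarization and level $n$ structure. It descends, together with these, to the field $K_{B_0}\subset K$. By Corollary \ref{moduli} this field has transcendence degree $\Var(A)$, and the descended abelian variety has the same variation. Now apply Theorem \ref{A} over $K_{B_0}$.
\end{proof}

In particular, for any $A$ with $\Var(A)>0$ and any prime $\ell\ne p$, the fields $K(A[\ell^m])$ are function fields of varieties dominating a variety of general type as soon as $\ell^m\ge c(g)p^g$. For abelian varieties this is an analogue, over bases of any dimension, of the theorem of Cadoret and Tamagawa recalled in the introduction. The threshold does not depend on the base.

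Finally we record what Theorem \ref{A} says for $d=1$.

\begin{cor}
Let $X$ be a smooth projective curve of genus $\gamma$, and let $A$ be an abelian variety over $K$ of dimension $g$ and level $n$, with $\Var(A)=1$. If $\gamma\le1$, or if $A$ has a place of bad reduction, then
\[n<c(g)p^g\max(1,2\gamma-1).\]
\end{cor}
\begin{proof}
We may assume that $\sigma=n/(c(g)p^g)$ is at least $1$. Theorem \ref{A} gives $2\gamma-2>(\sigma-1)\#D$. Hence $\gamma\ge2$, so $D\ne0$ by hypothesis, and then $\sigma<2\gamma-1$.
\end{proof}

\end{document}
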